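\documentclass[reqno,12pt]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Sb}{\overline{S}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\ep}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ad}{\operatorname{ad}^0}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

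\begin{document}

\title[Linear relations among partition values]{Linear relations among partition values modulo primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ahlgren, Beckwith and Raum showed that partition congruences $p(\ell Qn+\beta)\equiv0\pmod\ell$ with $\ell$ and $Q$ prime are scarce. We characterize all congruences $\sum c_i\,p(A_in+B_i)\equiv0\pmod\ell$, for every prime $\ell$, any number of terms and arbitrary progressions: each is a formal consequence of Hecke relations on the full modular group. In particular, the sequences $p(An+B)$ for which $\gcd(A,24B-1)$ is squarefree are linearly independent modulo $\ell$, once those which vanish by Ramanujan's congruences are removed. The proof uses the transcendence of the Tate parameter in characteristic $\ell$, representations of $\SL_2(\F_Q)$, and the Taylor--Wiles method applied to products with theta series.
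\end{abstract}

\maketitle

\section{Introduction}

Let $p(n)$ be the number of partitions of $n$, with $p(0)=1$ and $p(x)=0$ unless $x$ is a non-negative integer. The study of $p(n)$ modulo primes began with Ramanujan's congruences
\begin{equation}\label{eq:ram}
p(\ell n+\beta)\equiv0\pmod\ell\qquad(\ell=5,7,11,\quad 24\beta\equiv1\bmod\ell).
\end{equation}
By work of Kiming and Olsson \cite{KO} and of Ahlgren and Boylan \cite{ABo}, there are no others on progressions of modulus $\ell$. Larger moduli carry many congruences. Following examples of Atkin \cite{At}, Ono \cite{On} and Ahlgren, Allen and Tang \cite{AAT} found, for each prime $\ell\geq5$, infinitely many with moduli $\ell Q^4$ and $\ell Q^3$ respectively, where $Q$ is prime. Radu \cite{R1,R2} proved that any congruence $p(An+B)\equiv0\pmod\ell$ has $\ell\geq5$, $\ell\mid A$ and $\leg{1-24B}\ell\in\{0,-1\}$.

Ahlgren, Beckwith and Raum \cite{ABR} studied the intermediate moduli $\ell Q$ and $\ell Q^2$. Fix $\delta\in\{0,-1\}$, and let $S$ be the set of primes $Q$ which admit a congruence
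\begin{equation}\label{eq:lQ}
p(\ell Qn+\beta)\equiv0\pmod\ell,\qquad\leg{1-24\beta}\ell=\delta.
\end{equation}
Their main theorem states that $S$ has density zero unless the partition values in the class $\delta$ are extremely sparse modulo $\ell$. Ahlgren and Beckwith \cite{ABe} used a theorem of Dicks \cite{Di} to show that $S$ has density zero in all cases other than \eqref{eq:ram}. Raum \cite{Ra} showed that a congruence either restricts Hecke eigenvalues or gives rise to congruences with cube-free modulus.

These results concern one progression at a time. There are also congruences with several terms, such as Newman's \cite{Ne}
\begin{equation}\label{eq:newman}
p(13^3n+1007)\equiv6\,p(13n+6)\pmod{13}.
\end{equation}
In the other direction, a recent theorem of Ji \cite{Ji} amounts to the statement that $\sum_{j=0}^{A-1}p(An+B+j)$ is never eventually zero modulo a prime. Here we treat the general linear congruence
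\begin{equation}\label{eq:rel}
\sum_i c_i\,p(A_in+B_i)\equiv0\pmod\ell\qquad\text{for all large }n.
\end{equation}
The sum is finite, the $c_i$ are integers, and the $(A_i,B_i)$ are distinct pairs of integers with $A_i\geq1$.

We begin with a statement which involves only the partition function.

\begin{theorem}\label{thm:indep}
Let $\ell$ be any prime. Suppose that each $\gcd(A_i,24B_i-1)$ is squarefree. If $\ell\in\{5,7,11\}$, suppose also that none of these numbers is divisible by $\ell$. Then \eqref{eq:rel} holds only if $c_i\equiv0\pmod\ell$ for all $i$.
\end{theorem}

\begin{remark}
The case of a single term already shows that $S$ is empty outside of the cases \eqref{eq:ram}. Together with \cite[Theorem~1.6(1)]{ABR} it also disposes of the modulus $\ell Q^2$. The theorem says further that the sequences in \eqref{eq:lQ}, for all $Q$ and $\beta$ together and excluding those covered by \eqref{eq:ram}, satisfy no linear relation at all.
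\end{remark}

Square factors do produce relations, as \eqref{eq:newman} shows. To describe all of them we use the generating function
\[
h:=\frac1{\eta(24\tau)}=\sum a(n)q^n,\qquad a(n):=p\left(\frac{n+1}{24}\right),\qquad q:=e(\tau)=e^{2\pi i\tau}.
\]
Write $f[n]$ for the coefficient of $q^n$ in a series $f$, and set $(f|U_m)[n]:=f[mn]$. For primes $Q\nmid6\ell$, the Hecke operator of weight $-\frac12$ acts on series modulo $\ell$ by
\begin{equation}\label{eq:hecke}
(f|T_{Q^2})[n]:=f[Q^2n]+Q^{-2}\leg{-12n}Qf[n]+Q^{-3}f[n/Q^2].
\end{equation}
For squarefree $t$ and $(u,6)=1$ define operators $H_{t,u}$, multiplicative in $u$, by $H_{t,\ell^j}:=U_\ell^{2j}$ and
\[
H_{t,Q}:=T_{Q^2}-Q^{-2}\leg{-12t}Q,\qquad H_{t,Q^{j+1}}:=T_{Q^2}H_{t,Q^j}-Q^{-3}H_{t,Q^{j-1}}\quad(j\geq1).
\]
It follows from \eqref{eq:hecke} that every series $f$ satisfies
\begin{equation}\label{eq:H}
f[tu^2s]=(f|H_{t,u})[ts]
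\end{equation}
whenever $s\equiv1$ modulo each prime factor $Q\neq\ell$ of $u$.

Put $L_i(n):=24(A_in+B_i)-1$. Call two indices $i,j$ \emph{equivalent} if $L_i/L_j$ is constant and equal to the square of a rational number. Our main result places no condition on the progressions.

\begin{theorem}\label{thm:main}
Let $\ell$ be any prime, and suppose that the sum in \eqref{eq:rel} is non-empty and that no $c_i$ is divisible by $\ell$. Then \eqref{eq:rel} holds if and only if the following two conditions are met.
\begin{enumerate}
\item We have $\ell\geq5$, and for every $i$ we have $\ell\mid A_i$ and $\leg{1-24B_i}\ell\in\{0,-1\}$.
\item Let $I$ be an equivalence class, let $n$ be an integer with $L_i(n)>0$ for $i\in I$, and write $L_i(n)=tu_i^2$ with $t$ squarefree. Then, modulo $\ell$, the series
\[
h\,\Big|\sum_{i\in I}c_iH_{t,u_i}
\]
has no term with exponent in $t\,(\Z_\ell^\times)^2$.
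\end{enumerate}
\end{theorem}

By \eqref{eq:H}, the coefficient of $q^t$ in this series is $\sum_{i\in I}c_i\,p(A_in+B_i)$. So every congruence splits into one for each equivalence class, and each of these is part of a Hecke relation which holds on a full square class at $\ell$. As we will see, these are relations among cusp forms on $\SL_2(\Z)$. For example, \eqref{eq:newman} corresponds to the operator $U_{13}^2-6$, and Atkin's congruences correspond to the operators $H_{t,Q}$.

\begin{remark}
Both theorems remain true if the sum in \eqref{eq:rel} is only assumed to be eventually periodic modulo $\ell$, or more generally $\ell$-automatic; see Proposition~\ref{prop:split}. Our results are qualitative: we do not estimate how often a false congruence fails.
\end{remark}

The main step is a theorem about arbitrary cusp forms with the eta multiplier $\nu_\eta$. For $\ell\geq5$ and $(r,24)=1$, let $\Sb_k^{\,r}$ be the space of reductions modulo $\ell$ of the series $f(24\tau)$, where $f$ is a cusp form of weight $k$ and multiplier $\nu_\eta^r$ on $\SL_2(\Z)$ with $\ell$-integral rational coefficients.

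\begin{theorem}\label{thm:forms}
Let $\ell\geq5$ be prime. Let $f_t\in\Sb_k^{\,r}$ be indexed by finitely many positive squarefree integers $t\equiv r\pmod{24}$ with $\ell\nmid t$. Suppose that for some $M$ prime to $\ell$ we have
\[
\sum_tf_t[ts]=0\qquad\text{for all }s\equiv1\pmod M.
\]
Then each $f_t$ is supported on exponents of the form $m^2$ and $\ell m^2$.
\end{theorem}

The forms $\eta$ and $\eta^\ell$ show that these two square classes must be allowed. Bruinier \cite{Br} proved non-vanishing theorems of this kind for a single eigenform, under conditions on its Hecke eigenvalues. No such condition is needed here.

Section~\ref{sec:back} contains background material. In Section~\ref{sec:main} we reduce the first two theorems to the third. A transcendence theorem of Voloch separates terms whose linear forms $L_i$ are not proportional, and an extension of Radu's method gives condition~(1).

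Theorem~\ref{thm:forms} is proved in Section~\ref{sec:forms}. As in \cite{BGS}, we pass to integral weight by multiplying by theta series. If a form vanishes on a square class modulo $Q$, then many such products are annihilated by $T_Q$. By varying the theta series we obtain products which generate free modules over the diamond operators at Taylor--Wiles primes. Section~\ref{sec:TW} shows that the kernel of $T_Q$ is too small to contain them. The resulting statement is an analogue of Ihara's lemma; for a different use of the Taylor--Wiles method to prove such a lemma, see \cite{MS}.

\section{Background}\label{sec:back}

Fix a place of $\overline\Q$ above $\ell$, with valuation ring $\mathcal O$ and residue field $\F$. We follow Shimura \cite{Sh} for half-integral weight. Levels are divisible by $4$, a form \emph{of level $N$} is a form on $\Gamma_1(N)$, and $\langle u\rangle$ denotes a diamond operator.

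We use the following $q$-expansion principle. Let $f$ be weakly holomorphic of weight $k$ on $\Gamma(N)$ with coefficients in $\mathcal O$, and let $\gamma=\mat abcd\in\Gamma_0(\ell^{\ord_\ell N})$. Then $(c\tau+d)^{-k}f(\gamma\tau)$ has coefficients in $\mathcal O$, and it reduces to zero exactly when $f$ does. (Apply \cite[Proposition~2.2]{ABR} to $f^{24}\Delta^j$ with $j$ large.)

For $\ell\geq5$ it follows that $\Gamma_0(4)$ acts on the reductions of forms on the groups $\Gamma(N)$ with $\ell\nmid N$. We say that such a reduction has level $N$ if it is fixed by $\Gamma_1(N)$, and we write $\Sb_k(N)$ for the reductions of cusp forms of weight $k$ which have level $N$. If $k\geq2$ is an integer and $N\geq5$, then those which are fixed by $\Gamma_1(N)\cap\Gamma_0(N')$ lift to cusp forms on that group; this is the usual base change property (see \cite[\S1.7]{K1}).

Put $f_{\beta,M}:=\sum_{n\equiv\beta\,(M)}f[n]q^n$. If $f$ has level $N$, then $f_{\beta,M}$ has level $NM^2$, and
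\begin{equation}\label{eq:sq}
\langle u\rangle f_{\beta,M}=(\langle u\rangle f)_{u^{-2}\beta,M}\qquad\text{for }(u,NM)=1.
\end{equation}
This holds in characteristic zero, and also modulo $\ell$ if $\ell\nmid NM$. It underlies Radu's theorem on square classes \cite{R1}, and it follows by averaging the identity
\begin{equation}\label{eq:matrix}
\begin{pmatrix}1&y\\0&1\end{pmatrix}\begin{pmatrix}a&b\\c&d\end{pmatrix}
=\begin{pmatrix}a+cy&b-bcdy-cd^2y^2\\c&d-cd^2y\end{pmatrix}\begin{pmatrix}1&d^2y\\0&1\end{pmatrix}
\end{equation}
over $y\in M^{-1}\Z/\Z$ against a character. If $\psi$ is a function on $\Z$ of period $M$, then $\theta_{d,\psi}:=\sum_{x\in\Z}\psi(x)q^{dx^2}$ has weight $\frac12$ and level $4dM^2$. By \cite[\S2]{Sh} we have
\begin{equation}\label{eq:theta}
\langle u\rangle\theta_{d,\psi}=\theta_{d,\psi(u\,\cdot)}\qquad\text{for }u\equiv1\ (\mathrm{mod}\ 4d),\quad(u,M)=1.
\end{equation}

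In the rest of this section $\ell\geq5$. By \cite[\S2]{ABR} we have
\begin{equation}\label{eq:fl}
h|U_\ell\in\Sb_{(\ell-2)/2}^{\,-\ell},\qquad\sum_{\leg{-n}\ell=-1}a(n)q^n\in\Sb_{(\ell^2-2)/2}^{\,-1}.
\end{equation}
For primes $Q\geq5$, the Hecke operator on forms of weight $k$ with multiplier $\nu_\eta^r$ is given by
\begin{equation}\label{eq:heckek}
f[n]\longmapsto f[Q^2n]+Q^{k-\frac32}\leg{-1}Q^{k-\frac12}\leg{12n}Qf[n]+Q^{2k-2}f[n/Q^2].
\end{equation}
Suppose that $Q\neq\ell$. If $k+\frac12\equiv0\pmod{\ell-1}$, this agrees with \eqref{eq:hecke}. By quadratic reciprocity, $U_\ell$ carries \eqref{eq:hecke} to the operator \eqref{eq:heckek} of weight $(\ell-2)/2$.

\begin{lemma}\label{lem:weights}
Let $j\geq1$. Then $h|U_\ell^j$ lies in $\Sb_{(\ell-2)/2}^{\,-\ell}$ if $j$ is odd, and in $\Sb_{\ell-3/2}^{\,-1}$ if $j$ is even.
\end{lemma}

\begin{proof}
For $\ell\leq11$ these series vanish. For $\ell\geq13$, the operator \eqref{eq:heckek} with $Q=\ell$ reduces to $U_\ell^2$, which gives the odd case. If $f$ has weight $(\ell-2)/2$ and multiplier $\nu_\eta^{-\ell}$, then $f\eta^\ell$ is a cusp form of weight $\ell-1$ on $\SL_2(\Z)$, and $f|U_\ell\equiv\eta^{-1}\cdot(f\eta^\ell)|T_\ell$. This gives the even case.
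\end{proof}

\begin{lemma}\label{lem:period}
There is an integer $\mu\geq1$, depending only on $\ell$, $k$ and $r$, such that $f[v^{2\mu}n]=f[n]$ for all $f\in\Sb_k^{\,r}$, all $n$, and all primes $v\nmid6\ell$.
\end{lemma}

\begin{proof}
Let $U=U_v^2$, and let $T$ be the operator \eqref{eq:heckek} at $v$. Then $f|T|U=f|U^2+v^{2k-2}f$. Hence $U$ maps $\Sb_k^{\,r}+\Sb_k^{\,r}|U$ onto itself. The dimension of this $\F_\ell$-space is bounded independently of $v$.
\end{proof}

Let $\Theta=q\frac d{dq}$. Modulo $\ell$ it raises weights by $\ell+1$ and preserves levels, multipliers and cuspidality. Let $\omega(f)$ denote the filtration of a non-zero form $f$ modulo $\ell$; it is congruent to the weight modulo $\ell-1$. We have $\omega(\Theta f)\leq\omega(f)+\ell+1$, with equality if $\ell\nmid2\omega(f)$, and $\omega(f)\geq0$ if $f$ is holomorphic \cite{K2}. These facts extend to weakly holomorphic forms of half-integral weight if we put $\omega(f):=\omega(f\,\eta(24\tau)^{\ell j})-\ell j/2$ for large odd $j$. Indeed, the extra factor commutes with $\Theta$ and vanishes only at cusps. The next lemma is a filtration argument in the style of \cite{KO}.

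\begin{lemma}\label{lem:filt}
Let $\ell\geq13$ and $G\in\Sb_{(\ell-2)/2}(N)$. Then $G=0$ in each of the following cases.
\begin{enumerate}
\item For some $\ep\in\{\pm1\}$ we have $G[n]=0$ whenever $\leg n\ell=\ep$.
\item There is a weakly holomorphic form $G'$ modulo $\ell$ of weight $\ell-\frac32$ and level $N$ with $G'[n]+\leg u\ell G[n]=0$ whenever $n\equiv u^2\not\equiv0\pmod\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $k=(\ell-2)/2$ and $m=(\ell-1)/2\geq6$, and suppose that $G\neq0$. Then $\omega(G)=k$, so $\Theta G\neq0$, and hence $\Theta^2G\neq0$. We have $\omega(\Theta^2G)=k+2(\ell+1)-j(\ell-1)$, where $0\leq j\leq2$ since filtrations are non-negative. This number is positive and is congruent to $1+j$ modulo $\ell$. Each of the next $\ell-3$ applications of $\Theta$ therefore raises the filtration by $\ell+1$, and
\begin{equation}\label{eq:filt}
\omega(\Theta^iG)>(i-2)(\ell+1)\qquad\text{for }2\leq i\leq\ell-1.
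\end{equation}
In case (1) we have $\Theta^{1+m}G=-\ep\,\Theta G$, which contradicts \eqref{eq:filt}.

If $\ell\equiv3\pmod4$, then (2) implies (1), as we see by replacing $u$ by $-u$. If $\ell\equiv1\pmod4$, then (2) gives $(\Theta+\Theta^{1+m})(G'+\Theta^{m/2}G)=0$. So $\Theta^{1+3m/2}G$ is a sum of three forms whose weights are congruent to its own modulo $\ell-1$ and are less than $(m+2)(\ell+1)$. This contradicts \eqref{eq:filt}, since $3m/2-1\geq m+2$.
\end{proof}

Finally, we need some representation theory; see \cite{Ra} for a related approach to congruences. Let $Q\nmid6\ell N$ be prime. The quotient $\SL_2(\F_Q)$ of $\Gamma_1(N)$ acts on the forms modulo $\ell$ which are fixed by $\Gamma_1(N)\cap\Gamma(Q)$. We say that a residue $n$ modulo $Q$ \emph{occurs} in a module if $\mat1101$ has the eigenvalue $e(n/Q)$ there. The corresponding eigenvectors are the series with exponents in $n/Q+\Z$.

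Let $\chi$ be the quadratic character of a Borel subgroup. Since $\ell$ is odd, the induced representations over $\F$ have the following properties \cite[Chapters~5 and~9]{Bo}.
\begin{enumerate}
\item[(R1)] $\Ind\chi=\sigma_1\oplus\sigma_{-1}$, where $\sigma_\ep$ is irreducible of dimension $(Q+1)/2$. The residues which occur in $\sigma_\ep$ are $0$ and those with $\leg nQ=\ep$. The dual of $\sigma_\ep$ is $\sigma_{\ep'}$ with $\ep'=\leg{-1}Q\ep$.
\item[(R2)] $\Ind1$ has exactly one non-trivial composition factor. Its dimension is $Q$ or $Q-1$, and every non-zero residue occurs in it.
\end{enumerate}
For $f$ of half-integral weight and level $N$, let $X_Q(f)$ be the module generated by $f(\tau/Q)$. This vector transforms by $\chi$ under the lower triangular matrices, so $X_Q(f)$ is a quotient of $\Ind\chi$. The usual coset representatives show that it is spanned by
\begin{equation}\label{eq:span}
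f\left(\frac{\tau+x}Q\right)\quad(0\leq x<Q)\qquad\text{and}\qquad(\langle Q\rangle f)(Q\tau).
\end{equation}
Consequently
\begin{equation}\label{eq:occur}
\sigma_\ep\subseteq X_Q(f)\iff f[n]\neq0\text{ for some $n$ with }\leg nQ=\ep.
\end{equation}
In particular, if $f\neq0$ then $f$ is not supported on multiples of $Q$.

\section{Proof of Theorems~\ref{thm:indep} and~\ref{thm:main}}\label{sec:main}

In this section we assume Theorem~\ref{thm:forms}. We first separate the terms whose linear forms are not proportional. By Christol's theorem, the hypothesis of the next result says that the sum in \eqref{eq:rel} is $\ell$-automatic modulo $\ell$. It is certainly satisfied if \eqref{eq:rel} holds.

\begin{proposition}\label{prop:split}
Suppose that the reduction of $\sum_n\sum_ic_i\,p(A_in+B_i)q^n$ is algebraic over $\F(q)$. Let $J$ be a maximal set of indices for which the $L_i$ are proportional. Then $\sum_{i\in J}c_i\,p(A_in+B_i)\equiv0\pmod\ell$ for all $n\in\Z$.
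\end{proposition}

\begin{proof}
Let $K$ be the field of Puiseux series in $q$ over $\F$ which are algebraic over $\F(j)$, where $j$ is the modular invariant. Voloch \cite{Vo} proved that $q$ is transcendental over $\F(j)$, and hence over $K$ (see also \cite{Th}). We have $\eta\in K$. Indeed, there is an Eisenstein series $E_k\equiv1\pmod\ell$, and $\Delta^{-k}\equiv E_k^{12}/\Delta^k$ is a polynomial in $j$.

Put $\alpha_i=(24B_i-1)/(24A_i)\notin\Z$ and $g_i=\sum_np(A_in+B_i)q^{n+\alpha_i}$. This is a linear combination of the functions $1/\eta((\tau+x)/A_i)$, so $g_i\eta$ is algebraic over $\mathbb C(j)$. Since its coefficients are integers, $g_i\eta$ and $j$ satisfy a polynomial relation with coprime integer coefficients. Reducing this relation shows that $g_i\in K$.

The series in the statement is
\[
\sum_\alpha q^{-\alpha}\sum_{\alpha_i=\alpha}c_ig_i\in K[z,z^{-1}],
\]
where $z$ is a suitable root of $q$. Since $\F$ is algebraically closed, $\F(z)$ is algebraically closed in $K(z)$. So the series lies in $\F[z,z^{-1}]$, and each inner sum is constant. These sums have no constant term, so they vanish. It remains to note that $L_i$ and $L_{i'}$ are proportional exactly when $\alpha_i=\alpha_{i'}$.
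\end{proof}

We are led to relations of the form
\begin{equation}\label{eq:hom}
\sum_dc_d\,a(ds)\equiv0\pmod\ell\qquad\text{for all integers }s\equiv1\pmod M,
\end{equation}
where $d$ runs over finitely many positive integers congruent to $-1$ modulo $24$. We may assume that $M$ is divisible by $24\ell$ and by each $d$. Call $d$ \emph{polar} if $-d\in(\Z_\ell^\times)^2$. If $\ell\leq3$, then every $d$ is polar.

\begin{proposition}\label{prop:polar}
If \eqref{eq:hom} holds, then $\ell\mid c_d$ for every polar $d$.
\end{proposition}

\begin{proof}
For a residue class $C$ modulo $\ell^m$ with $m\geq1$, put $\Phi_C=\sum_{n\in C}a(n)q^{n/24}$. This is a linear combination of the functions $1/\eta(\tau+y)$ with $y\in24\ell^{-m}\Z$. Let $\gamma\in\SL_2(\Z)$ have first column $(a,c)$, where $c>0$ and $\ell^{2m}\mid c$. For these $y$, the first matrix on the right of \eqref{eq:matrix} is congruent to $\gamma$ modulo $24$, and the lower right entries also agree modulo every prime factor of $c$. By the explicit formula for $\nu_\eta$ in \cite[\S2]{ABR}, the two matrices have the same multiplier. So in weight $-\frac12$ we have
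\begin{equation}\label{eq:Phi}
\Phi_C|\gamma=\nu_\eta(\gamma)^{-1}\Phi_{a^2C}.
\end{equation}

For each $d$, let $C_d$ be the class of $d$ modulo the $\ell$-part of $dM$, and let $D$ be the prime-to-$\ell$ part of $dM/24$. Then
\[
g_d:=\sum_{s\equiv1\,(M)}a(ds)q^{s/24}=\frac1D\sum_{x=0}^{D-1}e\left(\frac{-dx}{24D}\right)\Phi_{C_d}\left(\frac\tau d+\frac xD\right).
\]
Discard the terms of \eqref{eq:hom} with $\ell\mid c_d$. Suppose that a polar $d$ remains, and let $d_0$ be the largest. Take $m$ large, choose $u$ with $u^2\equiv-d_0\pmod{\ell^m}$, and let $\gamma\in\SL_2(\Z)$ have first column $(u,\ell^m)$.

Write $u/(d\ell^m)+x/D=a_x/b_x$ in lowest terms with $b_x>0$, so that $\ell^m\mid b_x$. Put $\lambda_x=d\ell^m/b_x$. Then
\[
\frac{\gamma\tau}d+\frac xD=\gamma_x\left(\frac{\lambda_x^2}d\tau+y_x\right),
\]
where $y_x\in\Q$ and $\gamma_x\in\SL_2(\Z)$ has first column $(a_x,b_x)$. By \eqref{eq:Phi}, the contribution of $x$ to $g_d|\gamma$ is a root of unity times
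\[
D^{-1}\lambda_x^{-1/2}\,\Phi_{a_x^2C_d}\left(\frac{\lambda_x^2}d\tau+y_x\right).
\]
This has a pole exactly when $-1\in a_x^2C_d$, which requires $d$ to be polar. The order of the pole is then $\lambda_x^2/(24d)\leq d/24$, with equality only if $b_x=\ell^m$.

For $d=d_0$ we have $d\mid D$, so exactly one $x$ has $b_x=\ell^m$. It satisfies $a_x\equiv u/d_0\pmod{\ell^m}$, and hence $-1\in a_x^2C_{d_0}$. The coefficient of $q^{-d_0/24}$ in $\sum c_d\,g_d|\gamma$ is therefore a unit of $\mathcal O$. Since $\sum c_dg_d\equiv0\pmod\ell$, this contradicts the $q$-expansion principle.
\end{proof}

\begin{proposition}\label{prop:hom}
Suppose that $\ell\geq5$ and that \eqref{eq:hom} holds. For squarefree $t$ put $H_t:=\sum_{d=tu^2}c_dH_{t,u}$. Then, modulo $\ell$, the series $h|H_t$ has no term with exponent in $t\,(\Z_\ell^\times)^2$.
\end{proposition}

\begin{proof}
Let $M'$ be the prime-to-$\ell$ part of $M$. Let $G$ and $G'$ be the reductions of $\sum c_d(h|U_d)_{1,M'}$, summed over the $d$ with $\ord_\ell d$ odd and even respectively. By Lemma~\ref{lem:weights}, $G$ is a cusp form of weight $(\ell-2)/2$ and $G'$ is weakly holomorphic of weight $\ell-\frac32$. Both have level prime to $\ell$. By \eqref{eq:H}, for $s\equiv1\pmod{M'}$ we have
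\begin{equation}\label{eq:GG}
G[s]=\sum_{\ell\mid t}(h|H_t)[ts],\qquad G'[s]=\sum_{\ell\nmid t}(h|H_t)[ts].
\end{equation}

In characteristic zero, $h|U_d$ has character $\leg{12d}\cdot$. We apply to the congruence $\sum c_d(h|U_d)_{1,M}\equiv0$ the diamond operators which are trivial away from $\ell$. By \eqref{eq:sq} and the $q$-expansion principle, we obtain $G'[s]+\leg u\ell G[s]=0$ whenever $s\equiv u^2\not\equiv0\pmod\ell$. Hence $G=0$, by Lemma~\ref{lem:filt}(2) if $\ell\geq13$ and by \eqref{eq:ram} otherwise. It follows that $G'[s]=0$ when $\leg s\ell=1$.

For $\ell\mid t$ put $f_{t/\ell}=h|H_t|U_\ell\in\Sb_{(\ell-2)/2}^{\,-\ell}$. These forms vanish if $\ell\leq11$. Otherwise, since $G=0$, we may apply Theorem~\ref{thm:forms} to them. It shows that they vanish at all non-residues modulo $\ell$, so they are zero by Lemma~\ref{lem:filt}(1).

For $\ell\nmid t$, let $f_t$ be the part of $h|H_t$ supported on exponents $n$ with $\leg n\ell=\leg t\ell$. This projection equals $\frac12\bigl(\Theta^{\ell-1}+\leg t\ell\Theta^{(\ell-1)/2}\bigr)$ and commutes with each $T_{Q^2}$. By Proposition~\ref{prop:polar}, a term $H_{t,u}$ with $\ell\nmid u$ appears in $H_t$ only if $\leg{-t}\ell=-1$. So by \eqref{eq:fl} and Lemma~\ref{lem:weights}, after multiplying by powers of $E_{\ell-1}$, the $f_t$ lie in a common space $\Sb_k^{\,-1}$. By \eqref{eq:GG} we have $\sum f_t[ts]=0$ for all $s\equiv1\pmod{M'}$, and Theorem~\ref{thm:forms} applies. The exponents of $f_t$ are prime to $\ell$ and congruent to $-1$ modulo $24$, so none has the form $m^2$ or $\ell m^2$. Thus $f_t=0$.
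\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition (2) implies \eqref{eq:rel} by \eqref{eq:H}. Conversely, suppose that \eqref{eq:rel} holds, and let $J$ be as in Proposition~\ref{prop:split}. The $L_i$ with $i\in J$ are distinct positive multiples of one primitive form $\Lambda(n)=Mn+b$ with $M>0$. Take any $n_0$ with $\Lambda(n_0)>0$. Then
\[
L_i\bigl(n_0+\Lambda(n_0)x\bigr)=L_i(n_0)(1+Mx),
\]
so we obtain a relation \eqref{eq:hom} in which the $d$ are the numbers $L_i(n_0)$. By Proposition~\ref{prop:polar}, no positive value of any $L_i$ is polar. This is condition (1). Condition (2) follows from Proposition~\ref{prop:hom}, since two indices in $J$ are equivalent exactly when the corresponding $d$ have the same squarefree part.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:indep}]
Discard the terms with $\ell\mid c_i$, and suppose that an index $i$ remains. Each $L_i$ is the product of the squarefree number $\gcd(A_i,24B_i-1)$ and a primitive form. So the equivalence classes are singletons, and by Dirichlet's theorem $L_i$ takes a positive squarefree value $t$. By Theorem~\ref{thm:main} we have $\ell\geq5$ and $\ell\mid A_i$, and $h$ vanishes modulo $\ell$ on $t(\Z_\ell^\times)^2$.

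If $\ell\nmid t$, this is a congruence $p(\ell n+B_i)\equiv0$ with $24B_i\not\equiv1\pmod\ell$, contrary to \cite{KO}. If $\ell\mid t$, then $\ell\geq13$ by hypothesis. Lemma~\ref{lem:filt}(1) now gives $h|U_\ell\equiv0$, contrary to \cite{ABo}.
\end{proof}

\section{Proof of Theorem~\ref{thm:forms}}\label{sec:forms}

We will use the following result on forms of integral weight, which is proved in the next section. For a Galois representation $\rb$ over $\F$, a subscript $\rb$ denotes the corresponding generalized eigenspace of the Hecke and diamond operators away from $\ell$ and the level.

\begin{proposition}\label{prop:TW}
Let $\ell\geq5$ be prime, let $\kappa\geq2$ and $N\geq5$ be integers with $\ell\nmid N$, and let $Q\nmid N\ell$ be prime. Suppose that $\Sb_\kappa(N)_{\rb}\neq0$, and that the commutator subgroup of the image of $\rb$ is $\SL_2(\F')$ for a finite field $\F'\subset\F$ with $|\F'|>5$. Let $\alpha\in\F'\setminus\{0,\pm1\}$, and let $N'$ be a multiple of $NQ\ell$. Then there is a squarefree integer $Z$ with the following properties.
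\begin{enumerate}
\item Each prime $v\mid Z$ has $v\equiv1\pmod{N'}$, and $\rb(\Frob_v)$ has eigenvalues $\alpha^{\pm1}$.
\item If $G\in\Sb_\kappa(NZ)_{\rb}$ and $G|T_Q=0$, then $\sum_{u\in(\Z/Z\Z)^\times}\langle u\rangle G=0$. Here each $u$ is taken congruent to $1$ modulo $N$.
\end{enumerate}
\end{proposition}

We begin the proof of Theorem~\ref{thm:forms} by separating the indices $t$.

\begin{lemma}\label{lem:sep}
Let $f,f'\in\Sb_k(N)$ with $k\notin\Z$, and let $Q\nmid6\ell N$ be prime. If $f+f'|U_Q$ vanishes on the class $1$ modulo a power of $Q$, then both summands vanish on the class $1$ modulo $Q$.
\end{lemma}

\begin{proof}
The sum has level $NQ$. By \eqref{eq:sq} with $u\equiv1\pmod{NQ}$, it vanishes on the class $1$ modulo $Q$. The form $f'|U_Q$ has character $\leg\cdot Q$ on $\Gamma_1(N)\cap\Gamma_0(Q)$. So $(f'|U_Q)(\tau/Q)$ is fixed by the lower triangular matrices, and it generates a quotient of $\Ind1$. By (R1) and (R2), this module meets $X_Q(f)$ in zero. The components of the two generators at the residue $1$ lie in the respective modules and add to zero, so both vanish.
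\end{proof}

We may assume that $M$ is divisible by $24$ and by each $t$. Multiplying by $E_{\ell-1}$, we may also assume that $\kappa:=k+\frac12\geq2$. Suppose that a prime $Q$ divides some $t$, and let $M_1$ be the prime-to-$Q$ part of $M$. Apply Lemma~\ref{lem:sep} to
\[
f=\sum_{Q\nmid t}(f_t|U_t)_{1,M_1},\qquad f'=\sum_{Q\mid t}(f_t|U_{t/Q})_{Q,M_1}.
\]
We find that the hypothesis of the theorem holds separately for the $t$ with $Q\mid t$ and for those with $Q\nmid t$. Repeating this, we are reduced to a single form $f=f_t$. Since $f$ has a character, \eqref{eq:sq} gives
\begin{equation}\label{eq:vanish}
f[n]=0\qquad\text{if }n\in t\,(\Z_Q^\times)^2\text{ for every prime }Q\geq5\text{ dividing }M.
\end{equation}
No condition is needed at $2$ and $3$, because all exponents of $f$ are congruent to $t$ modulo $24$.

Suppose that the conclusion of the theorem fails. Then $f[n_0]\neq0$ for some $n_0$ which has odd order at a prime $Q_0\nmid6\ell$. We claim that the support of $f$ meets infinitely many square classes. If not, let $n_0,\dots,n_j$ represent the classes which it meets. For $i\geq1$ choose a prime $v_i\nmid6\ell$ with $\leg{n_0n_i}{v_i}=-1$. Then $f_{n_0,v_1\cdots v_j}$ is non-zero, has level prime to $Q_0$, and is supported on multiples of $Q_0$. This contradicts \eqref{eq:occur}.

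For each prime $Q\geq5$ dividing $M$ and each sign $\ep$, fix a positive integer $d$ prime to $\ell$ with $\leg{-d}Q=\ep$. Let $\Sigma$ be the set of primes which divide $M$ or one of these $d$. Let $\mu$ be as in Lemma~\ref{lem:period}. By the claim, $f[n^*]\neq0$ for some $n^*$ of odd order at a prime outside $\Sigma\cup\{\ell\}$. So we can fix a prime $P$ with
\begin{equation}\label{eq:P}
P>4\mu+10,\qquad P\equiv1\ \Bigl(\mathrm{mod}\ 8\ell\prod_{v\in\Sigma}v\Bigr),\qquad\leg{n^*}P=-1.
\end{equation}
Let $\cV$ be the $\F$-span of the cusp forms
\[
\sum_{\leg nP=-1}\phi(n)f[n]\,q^{m^2n},
\]
where $\phi$ is periodic, and $m$ and the period of $\phi$ are products of primes in $\Sigma$. By \eqref{eq:sq}, $\cV$ is stable under the diamond operators. For $Q\in\Sigma$ it is stable under $g\mapsto g_{\beta,Q^j}$ and $g\mapsto g(Q^2\tau)$. By Lemma~\ref{lem:period}, for each $g\in\cV$ there is an $N'$ such that
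\begin{equation}\label{eq:per}
g[v^{2\mu}n]=g[n]\qquad\text{for all $n$ and all primes }v\equiv1\pmod{N'}.
\end{equation}

\begin{proposition}\label{prop:ihara}
Let $Q\geq5$ be a prime factor of $M$, and suppose that $g\in\cV$ is non-zero and has level prime to $Q$. Let $\ep\in\{\pm1\}$. Then
\begin{enumerate}
\item $g[n]\neq0$ for some $n$ with $\leg nQ=\ep$, and
\item $g[Qn]\neq0$ for some $n$ with $\leg nQ=\ep$.
\end{enumerate}
\end{proposition}

Theorem~\ref{thm:forms} follows from this. Start with the part of $f$ on which $\leg nP=-1$. For each prime $Q\geq5$ dividing $M$ in turn, keep only the exponents in $t(\Z_Q^\times)^2$. Each step gives a non-zero element of $\cV$ whose level is prime to the remaining $Q$. The last of these contradicts \eqref{eq:vanish}.

To prove the proposition we need a product with a theta series whose Galois representation has large image.

\begin{lemma}\label{lem:large}
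Let $g\in\cV$ be non-zero, and let $d$ be a sufficiently large product of primes in $\Sigma$. Then there is a function $\phi:(\Z/P\Z)^2\to\F$ such that the cusp form
\begin{equation}\label{eq:F}
F=\sum_{n,x}\phi(n,x)\,g[n]\,q^{n+dx^2}
\end{equation}
of weight $\kappa$ has $F_{\rb}\neq0$ for some $\rb$ whose image has commutator subgroup $\SL_2(\F')$, with $|\F'|>2\mu+4$.
\end{lemma}

\begin{proof}
The form $g$ is the part with $\leg nP=-1$ of a form $g^*$ whose level involves only primes in $\Sigma$. Let $Y\cong\sigma_{-1}$ be the corresponding summand of $X_P(g^*)$. By \eqref{eq:span}, its eigenspace for a non-residue $\beta$ is spanned by $g_{\beta,P}(\tau/P)$.

Since $\leg dP=1$, the module $Y'=X_P(\theta_{d,1})$ is isomorphic to $\sigma_1$. It has the basis
\[
\sum_{x\equiv\pm y\,(P)}q^{dx^2/P},\qquad0\leq y\leq\tfrac{P-1}2.
\]
The leading exponents of these series differ by at least $d/P$, while those of the non-zero elements of $Y$ are bounded. So for large $d$, multiplication is injective on $Y\otimes Y'$.

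Let $\xi$ be a character of order $(P+1)/2$ of the norm one subgroup of $\F_{P^2}^\times$. Its order is odd, so $\xi(-1)=1$. Let $\pi$ be the associated cuspidal representation of $\SL_2(\F_P)$ in characteristic zero. The characters of $\sigma_{-1}\otimes\sigma_1$ and $\pi$ are unchanged on multiplying the argument by $-1$. They take the values $(P+1)^2/4$ and $P-1$ at the identity, and $(1-P)/4$ and $-1$ at the $P^2-1$ non-trivial unipotent elements. Their product vanishes at regular semisimple elements \cite[Chapter~5]{Bo}. Hence their inner product is $1$.

Since $\ell\nmid P+1$, the central idempotent $e_\pi$ is $\ell$-integral. So $e_\pi(YY')$ is the reduction of $\pi$, in which every non-zero residue occurs. Let $F_0\neq0$ be an eigenvector in $e_\pi(YY')$ for a non-residue. Non-residues do not occur in $Y'$, so $F_0$ does not involve the eigenvector of $Y$ for the residue $0$. Therefore $F:=F_0(P\tau)$ has the form \eqref{eq:F}.

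Choose a semisimple $\rb$ with $F_{\rb}\neq0$. We can lift $F_0$ to characteristic zero and apply $e_\pi$. So $\rb$ comes from an eigenform whose local component at $P$ has $\pi$ in its space of vectors fixed by the principal congruence subgroup. This component is supercuspidal of depth zero. By local-global compatibility \cite{C1}, inertia at $P$ acts through two characters which are exchanged by Frobenius and whose ratio has order $(P+1)/2$. This order is prime to $\ell$, so the same holds for $\rb$. In particular $\rb$ is irreducible, and its projective image is not $A_4$, $S_4$ or $A_5$.

Suppose that the projective image is dihedral, and let $K$ be the quadratic field fixed by its cyclic subgroup of index two. Inertia at $P$ maps into this subgroup and Frobenius does not, so $P$ is inert in $K$. But then $K$ is unramified at all primes outside $\Sigma\cup\{\ell\}$, and $P$ splits in every such field by \eqref{eq:P}.

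By Dickson's theorem \cite[Theorem~2.47]{DDT}, the projective image is therefore $\operatorname{PSL}_2(\F')$ or $\operatorname{PGL}_2(\F')$ after conjugation. It has an element of order $(P+1)/2$, so $|\F'|+1\geq(P+1)/2>2\mu+5$. The commutator subgroup of the image is then $\SL_2(\F')$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ihara}(1)]
Suppose that $g[n]=0$ whenever $\leg nQ=\ep$. Take the integer $d$ with $\leg{-d}Q=\ep$ which was fixed above, and multiply it by a large power of $4$. We first show that
\begin{equation}\label{eq:TQ}
(g_{\beta,P}\,\theta_{d,\psi})|T_Q=0
\end{equation}
for every $\beta$ and every $\psi$ whose period is prime to $\ell Q$.

We may assume that both factors are non-zero. By \eqref{eq:occur}, $X_Q(g_{\beta,P})$ is $\sigma_{-\ep}$, and $X_Q(\theta_{d,\psi})$ is the dual of $\sigma_\ep$. So their tensor product has no non-zero invariant vector. The vector $g_{\beta,P}(\tau/Q)\otimes\theta_{d,\psi}(\tau/Q)$ is fixed by the lower triangular subgroup. The sum of its $Q+1$ translates is invariant, and hence zero. Multiplication carries this sum to $Q$ times the left side of \eqref{eq:TQ}, which proves the claim.

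Take $F$, $\rb$ and $\F'$ from Lemma~\ref{lem:large}. Let $N$ be a multiple of $4dP^2$, prime to $\ell Q$, such that each $g_{\beta,P}$ has level $N$. Let $\alpha$ generate $(\F')^\times$, so that $\alpha^{2\mu}\neq1$. Let $N'$ be a multiple of $NQ\ell$ for which \eqref{eq:per} holds, and let $Z$ be given by Proposition~\ref{prop:TW}.

We consider three subsums of \eqref{eq:F}, each defined by a condition on $x$.
\begin{itemize}
\item For $z\mid Z$, the subsum $F^{(z)}$ is taken over the $x$ with $z^\mu\mid x$.
\item The subsum $F^\flat$ is taken over the $x$ with $v^\mu\nmid x$ for every prime $v\mid Z$.
\item The subsum $F^\sharp$ is taken over the $x=x_1x_2$ with $0<x_1\mid Z^{\mu-1}$ and $x_2\equiv1\pmod Z$.
\end{itemize}
By \eqref{eq:per} we have $F^{(z)}|U_z^{2\mu}=F$. Inclusion-exclusion then gives
\[
F^\flat|U_Z^{2\mu}=F\Big|\prod_{v\mid Z}(U_v^{2\mu}-1).
\]
By \eqref{eq:theta}, $F^\sharp$ is fixed by $\Gamma_1(NZ)\cap\Gamma_0(Z^{2\mu})$, and $\sum_{u\in(\Z/Z\Z)^\times}\langle u\rangle F^\sharp=F^\flat$. By \eqref{eq:TQ}, it is annihilated by $T_Q$. Put $G:=F^\sharp|U_Z^{2\mu}$. Then $G\in\Sb_\kappa(NZ)$, and
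\[
G|T_Q=0,\qquad\sum_u\langle u\rangle G=F\Big|\prod_{v\mid Z}(U_v^{2\mu}-1).
\]
Applying Proposition~\ref{prop:TW} to $G_{\rb}$, we find that $\prod(U_v^{2\mu}-1)$ annihilates $F_{\rb}$.

On the other hand, $F_{\rb}$ has level $N$, and $\rb(\Frob_v)$ has eigenvalues $\alpha^{\pm1}$. So for each $v\mid Z$, the form $F_{\rb}$ is annihilated by a power of $(U_v-\alpha)(U_v-\alpha^{-1})$. Since $\alpha^{2\mu}\neq1$, each $U_v^{2\mu}-1$ is invertible on the module which $F_{\rb}$ generates under the $U_v$. Thus $F_{\rb}=0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ihara}(2)]
Let $g$ have level $N$ with $Q\nmid N$, and suppose that $g[Qn]=0$ whenever $\leg nQ=\ep$. By \eqref{eq:sq}, each $\langle u\rangle g$ has the same property. Write $g=g_1+g_{-1}$, where $g_\delta(\tau/Q)$ lies in the $\sigma_\delta$-part of $X_Q(g)$, and choose $\delta$ with $g_\delta\neq0$. By \eqref{eq:span} we have $g_\delta\in\cV$, and by (R1) we have $g_\delta[n]=0$ when $\leg nQ=-\delta$. We will show that $g_\delta$ has level $N$, which contradicts part (1).

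The vector $g_\delta(\tau/Q)$ transforms by $\chi$ under the lower triangular matrices, so $g_\delta$ is fixed by $\Gamma_1(N)\cap\Gamma_0(Q)$. It therefore generates a quotient $Y$ of $\Ind1$. Choose $\gamma=\mat abcd\in\Gamma_1(N)$ with $Q\mid d$. Then $Y$ is spanned by $g_\delta$ and the integer translates of $g_\delta|\gamma$. We have
\[
\mat Q001\gamma=\gamma'\mat100Q,\qquad\gamma'=\mat{Qa}bc{d/Q}\in\Gamma_0(N).
\]
The image of $X_Q(g)$ under $\gamma'$ lies in the span of the series \eqref{eq:span} formed from the $\langle u\rangle g$. It follows that $g_\delta|\gamma$ is a linear combination of the series
\[
(\langle u\rangle g)\left(\frac\tau{Q^2}+\frac xQ\right)\qquad\text{and}\qquad(\langle u\rangle g)(\tau).
\]
By assumption, none of these has a term $q^{n/Q}$ with $\leg nQ=\ep$. So these residues do not occur in $Y$, and by (R2) all composition factors of $Y$ are trivial. The group $\SL_2(\F_Q)$ is generated by elements of order $Q\neq\ell$, so it acts trivially on $Y$. Thus $g_\delta$ has level $N$.
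\end{proof}

\section{Proof of Proposition~\ref{prop:TW}}\label{sec:TW}

We use the auxiliary primes of Taylor and Wiles \cite{TW} and Kisin's presentation of deformation rings \cite[\S3.2]{Ki2}; see \cite[\S\S3, 5]{Ge} for an exposition. Let $W$ be the ring of integers of a sufficiently large finite extension of $\Q_\ell$, with uniformizer $\varpi$. In this section $S$ is the set of primes dividing $NQ\ell$, and $G_S$ is the Galois group of the maximal extension of $\Q$ unramified outside $S$ and $\infty$. Let $\ad$ be the trace zero adjoint of $\rb$, and put
\[
r:=\dim H^1(G_S,\ad(1)),\qquad j:=4|S|-1.
\]
Let $w$ be a power of $\ell$. We construct an integer $Z$ for each $w$, and show that it has the required properties when $w$ is large. Implied constants are independent of $w$.

\subsection{The primes}
Let $L$ be obtained by adjoining the $N'w$-th roots of unity to the field cut out by $\rb$. The commutator subgroup of $\Gal(L/\Q)$ is $\SL_2(\F')$. It acts absolutely irreducibly on $\ad$, and $H^1(\SL_2(\F'),\ad)=0$ since $|\F'|>5$ \cite[Lemma~2.48]{DDT}. Hence $H^1(\Gal(L/\Q),\ad(1))=0$.

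A cocycle $c$ which represents a non-zero class in $H^1(G_S,\ad(1))$ therefore restricts to a non-zero homomorphism on $\Gal(\overline\Q/L)$. By irreducibility its values span $\ad(1)$. Let $\gamma=\operatorname{diag}(\alpha,\alpha^{-1})\in\SL_2(\F')$. Since $(\gamma-1)\ad(1)$ is a proper subspace, some lift $\sigma$ of $\gamma$ has $c(\sigma)$ outside it. By Chebotarev's theorem there are infinitely many primes $v$ with Frobenius $\gamma$ in $L$ at which the class of $c$ is locally non-zero.

Repeating this, we find distinct primes $v_1,\dots,v_r\equiv1\pmod{N'w}$ with Frobenius $\gamma$ such that no non-zero class in $H^1(G_S,\ad(1))$ is trivial at all of them. Put $Z=v_1\cdots v_r$. Then (1) holds.

\subsection{The deformation ring}
Fix the lift of $\det\rb$ which is the product of the $(\kappa-1)$st power of the cyclotomic character and a character of order prime to $\ell$. For $v\in S$ let $R_v$ be the reduced, $W$-flat ring which classifies the following framed local lifts with this determinant.
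\begin{itemize}
\item For $v\mid N$ we take all lifts. The relative dimension over $W$ is $3$ \cite[\S3]{Ge}.
\item For $v=\ell$ we take crystalline lifts with Hodge--Tate weights $0$ and $\kappa-1$. The relative dimension is $4$ \cite{Ki1}.
\item For $v=Q$ we take unramified lifts. The ring is a power series ring over $W$ in three variables.
\end{itemize}
Consider the deformations of $\rb$ with this determinant which are unramified outside $S$ and the $v_i$, are framed at $S$, and satisfy these local conditions. Our choice of primes makes the dual Selmer group vanish. So their universal ring is a quotient of
\[
R_\infty:=\Bigl(\widehat\bigotimes_{v\in S}R_v\Bigr)[[x_1,\dots,x_{r+|S|-2}]]
\]
(see the proof of \cite[Proposition~3.2.5]{Ki2}). This ring does not depend on $w$, and $\dim R_\infty/\varpi=r+j$.

Let $t_Q\in R_Q$ be the trace of Frobenius. If $t_Q$ is a unit, then $T_Q$ is invertible on $\Sb_\kappa(NZ)_{\rb}$ and (2) is trivial. Otherwise, $t_Q$ is a non-zero element of the maximal ideal of the domain $R_Q/\varpi$. So the ring $\overline R:=R_\infty/(\varpi,t_Q)$ has
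\begin{equation}\label{eq:dim}
\dim\overline R=r+j-1.
\end{equation}

\subsection{The dimension count}
Suppose that $G$ violates (2). Let $\Delta\cong(\Z/w\Z)^r$ be the quotient of $(\Z/Z\Z)^\times$ by its $w$-th powers. Let $X\subseteq\Sb_\kappa(NZ)_{\rb}$ be the subspace on which these powers act trivially. Replacing $G$ by the sum of its translates under the $w$-th powers, we may assume that
\[
G\in X,\qquad G|T_Q=0,\qquad\sum_{u\in\Delta}\langle u\rangle G\neq0.
\]
Every non-zero ideal of $\F[\Delta]$ contains $\sum_{u\in\Delta}u$, so $G$ generates a free $\F[\Delta]$-module.

Let $\T$ be the $W$-algebra generated by the Hecke and diamond operators away from $NZ\ell$ in weight $\kappa$ and level $NZ$, localized at $\rb$. It is reduced and $W$-flat, and it carries a deformation $\rho$ of $\rb$ \cite{C2}. Let $\psi$ be the part of the diamond character whose order is a power of $\ell$, and put $\rho'=\rho\otimes\psi^{-1/2}$. Since $\psi$ is unramified at $\ell$ and $Q$, the deformation $\rho'$ satisfies the conditions above. It is defined over the $W$-subalgebra $\T'\subseteq\T$ generated by its traces \cite{C2}. Adding the $j$ framing variables, we obtain a surjection $R_\infty\to\T'[[z_1,\dots,z_j]]$.

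Let $A$ be the quotient of $\T'$ by the annihilator of $G$. The image of $t_Q$ in $\T$ is a unit times $T_Q$. So we have a surjection
\begin{equation}\label{eq:surj}
\overline R\longrightarrow B:=A[z_1,\dots,z_j]/(z_1^w,\dots,z_j^w).
\end{equation}

We first bound the length of $B$ from below. On inertia at $v_i$, the trace of $\rho$ is $1+\psi$. So $\T'$ contains an element which acts on $X$ as
\[
\delta_i+\delta_i^{-1}-2=\delta_i^{-1}(\delta_i-1)^2,
\]
where $\delta_i$ generates the $i$th factor of $\Delta$. The monomials in these $r$ elements with all exponents less than $w/2$ are linearly independent in $\F[\Delta]$. Since $\F[\Delta]G$ is free, they are independent in $A$. Therefore
\begin{equation}\label{eq:lower}
\operatorname{length}B\geq2^{-r}w^{r+j}.
\end{equation}

For an upper bound, note that $X^\Delta$ is the $\rb$-part of the space of cusp forms modulo $\ell$ on $\Gamma_1(N)\cap\Gamma_0(Z)$, and that these forms lift to characteristic zero. No eigenform which contributes is new at $v_i$, since the eigenvalues of $\rb(\Frob_{v_i})$ would then have ratio $v_i\equiv1\pmod\ell$. So
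\[
\dim X^\Delta=2^r\dim\Sb_\kappa(N)_{\rb}=O(1).
\]
Let $\mathfrak a$ be the augmentation ideal of $\F[\Delta]$. The subspaces $X[\mathfrak a^i]$ form a filtration of $X$ of length $O(w)$, and each graded piece embeds as a $\T$-module in a sum of copies of $X^\Delta$. So a power of the maximal ideal of $\T$ with exponent $O(w)$ annihilates $X$. It follows that a power of the maximal ideal of $B$ with exponent $O(w)$ is zero.

By \eqref{eq:dim} and \eqref{eq:surj}, the Hilbert--Samuel polynomial of $\overline R$ now gives $\operatorname{length}B=O(w^{r+j-1})$. For large $w$ this contradicts \eqref{eq:lower}. This proves Proposition~\ref{prop:TW}, and with it Theorems~\ref{thm:indep}--\ref{thm:forms}. \qed

\end{document}
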